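\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Zp{\mathbb{Z}/p\mathbb{Z}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The exact minimum in the Littlewood problem modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Green and Konyagin asked for the least Wiener norm $S(p)$ of a subset of $\Zp$ of size $\lfloor p/2\rfloor$. We show that for all large primes $p$ the minimisers are precisely the arithmetic progressions, so that
\[ S(p)=\frac{p-1}{2p}+\frac1{2p}\sum_{r=1}^{p-1}\Big|\sec\frac{\pi r}{p}\Big|.\]
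For sets of every size we prove the strong Littlewood conjecture modulo $p$ up to an additive constant, with a gain which is logarithmic in the distance to the nearest progression. Combined with a theorem of Alsalem, this gives the exact conjecture for all sets of density at most a small absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Littlewood conjectured that the exponential sum over any set of $n$ integers has $L^1$-norm $\gg\log n$, and this was proved by Konyagin \cite{K} and by McGehee, Pigno and Smith \cite{MPS}. The strong form of the conjecture says that the norm is least for an arithmetic progression. It has just been proved by Alsalem, first for large $n$ \cite{A1} and then, with computer assistance, for all $n$ \cite{A2}. All of these arguments use the ordering of $\Z$.

Green and Konyagin \cite{GK} took up the problem in $\Zp$, where no ordering is available. For $f:\Zp\to\R$ put
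\[ \widehat f(r):=\sum_x f(x)e(rx/p),\qquad \|f\|_W:=\E_r|\widehat f(r)|,\]
where $e(\theta)=e^{2\pi i\theta}$ and $\E$ is the average over $\Zp$. The Wiener norm $\|f\|_W$ is the quantity called $\|\widehat f\|_1$ in \cite{GK}. It is submultiplicative and dominates $\|f\|_\infty$. Convolutions and the norms $\|f\|_q$ are taken with counting measure. All progressions of size $n$ have the same Wiener norm, which we call $L(n,p)$.

\begin{question}[Green and Konyagin]\label{q1}
Determine $S(p)$, the least value of $\|1_A\|_W$ over sets $A\subseteq\Zp$ with $|A|=\lfloor p/2\rfloor$.
\end{question}

They proved that $S(p)\gg(\log p/\log\log p)^{1/3}$ and suggested, by analogy with the strong Littlewood conjecture, that an interval gives the truth. Sanders \cite{S1} raised the exponent to $1/2-o(1)$. For sets of other sizes see Konyagin and Shkredov \cite{KS} and Sanders \cite{S2}; the latter work gives $\|1_A\|_W\geq(\log|A|)^{1/4-o(1)}$ when $|A|\leq p/2$. We answer Question \ref{q1} exactly for all large $p$.

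\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that, if $p$ is sufficiently large and $A\subseteq\Zp$ has size $\lfloor p/2\rfloor$, then either $A$ is an arithmetic progression or $\|1_A\|_W\geq L(|A|,p)+c$. In particular, for such $p$,
\[ S(p)=\frac{p-1}{2p}+\frac1{2p}\sum_{r=1}^{p-1}\Big|\sec\frac{\pi r}{p}\Big|=\frac1\pi\log p+O(1).\]
\end{theorem}

The natural strong Littlewood conjecture modulo $p$ is that $\|1_A\|_W\geq L(|A|,p)$ for every $A$. The right-hand side is rather irregular. For $1\leq n\leq p/2$ it lies between $\frac1\pi\log n-O(1)$ and $\frac4{\pi^2}\log n+O(1)$, its position depending on the rational approximations to $n/p$. Our main technical result proves the conjecture up to a bounded error, uniformly in $n$. Write $d(A)$ for the least value of $|A\triangle P|$ over progressions $P$ with $|P|=|A|$.

\begin{theorem}\label{thm2}
There are absolute constants $c,C>0$ such that, for every prime $p$ and every $A\subseteq\Zp$,
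\[ \|1_A\|_W\geq L(|A|,p)+c\log(1+d(A))-C.\]
\end{theorem}

Moving a block at the end of an interval shows that no more than a logarithmic gain is possible. At small densities the constant $C$ can be removed.

\begin{theorem}\label{thm3}
There is an absolute constant $c>0$ such that, if $A\subseteq\Zp$ and $\min(|A|,p-|A|)\leq cp$, then either $A$ is an arithmetic progression or $\|1_A\|_W\geq L(|A|,p)+c$.
\end{theorem}

Theorem \ref{thm3} is deduced from Theorem \ref{thm2} and the theorem of \cite{A2}. Theorems \ref{thm1} and \ref{thm2} use no result of \cite{A1,A2}, but we borrow two ideas from those papers. One is to split the norm into scales by means of the function $H_f$ below; related quantities appear in work of Kleme\v s \cite{Kl}. The other is to look for a product of difference operators which makes $1_A$ sparse. What replaces the ordering is the fact that the minors of the matrix $(1_A(x-y))$ are integers. We introduce this in \S\ref{sec2} and develop it in \S\ref{sec3}. In \S\ref{sec4} we use it to find a progression, and the theorems are proved in \S\ref{sec5}.

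\section{The determinant argument, and a first lower bound}\label{sec2}

In this section we show that $S(p)\gg\log p$. This illustrates the method and supplies a lemma needed later. For $s>0$ let
\[ H_f(s):=s\,\E_r\log\big(1+|\widehat f(r)|^2/s^2\big).\]
Since $\int_0^\infty\log(1+x^2/s^2)\,ds=\pi x$ for $x\geq0$, we have
\begin{equation}\label{total}
\int_0^\infty H_f(s)\frac{ds}s=\pi\|f\|_W.
\end{equation}
It is also easy to check that
\begin{equation}\label{mono}
H_f(s)/s\ \text{is non-increasing and}\ sH_f(s)\ \text{is non-decreasing}.
\end{equation}
Write $f_{>s}$, $f_{\leq s}$ and $f_{(a,b]}$ for the parts of the Fourier series of $f$ in which $|\widehat f(r)|$ lies in the indicated range. As $\log(1+x)\geq\frac12\min(x,1)$,
\begin{equation}\label{split}
\#\{r:|\widehat f(r)|>s\}\leq 2pH_f(s)/s,\qquad \|f_{\leq s}\|_2^2\leq 2sH_f(s).
\end{equation}
If $a\leq x\leq b$, the integrals of $\log(1+x^2/s^2)$ over $s<a$ and over $s>b$ are at most $4a\log(1+x^2/a^2)$ and $2b\log(1+x^2/b^2)$ respectively. Hence
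\begin{equation}\label{band}
\pi\|f_{(a,b]}\|_W\leq\int_a^bH_f(s)\frac{ds}s+4H_f(a)+2H_f(b).
\end{equation}

\begin{lemma}\label{small}
Let $f:\Zp\to\Z$, let $1\leq m\leq p/2$ be an integer and put $s=p/m$. If $H_f(s)\leq1/20$ then $\|f-c\|_2^2\leq s$ for some integer $c$.
\end{lemma}

\begin{proof}
Let $g(x)$ be an integer nearest to $f_{>s}(x)$, and put $\psi=g-f_{>s}$. Then $|\psi|\leq\min(\frac12,|f_{\leq s}|)$. By \eqref{split} we have $\|\psi\|_2^2\leq s/10$ and $\|f-g\|_2^2\leq s$, so it suffices to show that $g$ is constant.

Suppose not. The cyclotomic polynomial is irreducible, so $\widehat g(r)\neq0$ for $r\neq0$, and the matrix $(g(x-y))$ has rank at least $p-1$. We build a nonsingular submatrix $X=(g(x_i-y_j))_{i,j\leq m}$ one pivot at a time. After $k<m$ steps the Schur complement has rank at least $p-1-k\geq p/2$. It therefore has a set of at least $p/2$ nonzero entries lying in distinct rows and columns. Let $(x_{k+1},y_{k+1})$ be the position of one of these, chosen uniformly at random.

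For $i\neq j$ the pair $(x_i,y_j)$ takes each value with probability at most $4/p^2$. The matrix $Y=(\psi(x_i-y_j))$ thus has expected squared Hilbert--Schmidt norm at most $m/4+4m^2\|\psi\|_2^2/p\leq0.65m$. Fix an outcome with $\|Y\|_{HS}^2\leq0.65m$.

Let $\Gamma=\{r:|\widehat f(r)|>s\}$, so that $|\Gamma|\leq m/10$. For $r\in\Gamma$ put $U_{ir}=m^{-1/2}e(-rx_i/p)$ and $V_{rj}=m^{-1/2}e(ry_j/p)$, and let $D$ be diagonal with entries $s/\widehat f(r)$. Then $X=Y+UD^{-1}V$, so
\[ |\det X|=\frac{|\det M|}{|\det D|},\qquad\text{where }M=\begin{pmatrix}Y&U\\V&-D\end{pmatrix}.\]
Applying $\log x\leq x-1$ to the eigenvalues of $M^*M$ gives
\[ 2\log|\det M|\leq(0.65m+3|\Gamma|)-(m+|\Gamma|)\leq-0.15m.\]
Also $-2\log|\det D|\leq mH_f(s)\leq0.05m$. So $|\det X|<1$, which is impossible for a nonzero integer.
\end{proof}

If $1\leq|A|\leq p/2$, the lemma and \eqref{mono} give $H_{1_A}(s)\geq1/40$ for $3\leq s<|A|/2$. By \eqref{total} it follows that $\|1_A\|_W\gg\log|A|$.

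\section{Properties of random submatrices}\label{sec3}

For an interval, $H_f$ is typically between $1$ and $4/\pi$, far outside the range of Lemma \ref{small}. The point of this section is that integrality remains useful as long as $H_f<2$, because a random submatrix then has a large kernel.

Throughout the section $K<2$ is fixed, $f:\Zp\to\Z$, and $m\leq p$ is an integer which is sufficiently large in terms of $K$. We put $s=p/m$ and assume that $H_f(s)\leq K$. Implied constants may depend on $K$. Let $x_1,x_2,\dots,y_1,y_2,\dots$ be independent and uniform in $\Zp$, let $X_{a,b}=(f(x_i-y_j))_{i\leq a,j\leq b}$, and let $\rho(a,b)$ be the expected rank of $X_{a,b}$.

\begin{lemma}\label{rank}
For $a,b\leq m$ we have $\E\log\det(1+X_{a,b}^TX_{a,b})\leq Km$. Moreover $\rho(m,m)\leq(1-6\eta)m$ for some $\eta=\eta(K)\in(0,\frac1{10})$.
\end{lemma}

\begin{proof}
Let $\sigma_k$ be the $k$th elementary symmetric function of the numbers $|\widehat f(r)|^2$. It is the sum of the squares of the $k\times k$ minors of $(f(x-y))$, and $\sum_ks^{-2k}\sigma_k=e^{mH_f(s)}\leq e^{Km}$. If $\Sigma_k$ is the sum of the squares of the $k\times k$ minors of $X_{a,b}$, then
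\[ \E\Sigma_k=\binom ak\binom bk\frac{k!^2}{p^{2k}}\sigma_k\leq s^{-2k}\sigma_k\prod_{i<k}(1-i/m)^2.\]
Summing over $k$ and using Jensen's inequality gives the first claim.

Now take $a=b=m$ and $k=\lceil(1-7\eta)m\rceil$. Since $\int_0^1\log(1-x)\,dx=-1$, the product is at most $e^{-(1+K/2)m}$ when $\eta$ is small and $m$ is large. Then $\E\Sigma_k\leq\eta$. As $\Sigma_k$ is a non-negative integer, the rank is at least $k$ with probability at most $\eta$.
\end{proof}

It follows that on a large rectangle the matrix of $f$ has low rank apart from a sparse error. It will be essential that the error has bounded denominators.

\begin{lemma}\label{approx}
There are $\epsilon_0,T>0$ and an integer $N\geq1$, depending only on $K$, with the following property. Let $\Gamma\subseteq\Zp$ have size at most $\epsilon_0m$. Then there are points $y_1,\dots,y_b$ with $b\leq m$, sets $R,R'\subseteq\Zp$ with $|R|+|R'|\geq(1+0.7\eta)p$, and real numbers $c_j(y)$ for $y\in R'$, such that
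\begin{equation}\label{coeff}
\sum_jc_j(y)^2\leq T^2,\qquad \sum_jc_j(y)e(ry_j/p)=e(ry/p)\quad(r\in\Gamma),
\end{equation}
and such that the function
\begin{equation}\label{error}
E(x,y):=f(x-y)-\sum_jc_j(y)f(x-y_j)
\end{equation}
on $R\times R'$ takes values in $N^{-1}\Z$ and is nonzero at $O(ps)$ points.
\end{lemma}

\begin{proof}
Given $X=X_{a,b}$, call $x$ \emph{dependent} if the row $(f(x-y_j))_j$ lies in the row space of $X$. Call $y$ dependent if the column $(f(x_i-y))_i$ equals $Xc$ for some $c$, and write $\ell(y)$ for the least Euclidean norm of such a $c$. If $x$ and $y$ are both dependent, \eqref{error} does not depend on the choice of $c$.

Let $\alpha$ and $\beta$ be the proportions of $x$ and of $y$ which are not dependent. Let $\gamma$ be the proportion of pairs $(x,y)$ which are both dependent and have $E(x,y)\neq0$. Finally let $\lambda=\E_y1_{y\text{ dependent}}\log(1+\ell(y)^2)$.

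\emph{Choosing the sample.} Adjoining a random row, a random column, or both increases the rank on average by $\alpha$, $\beta$ and $\alpha+\beta+\gamma$ respectively. Thus $\E(\alpha+\beta)\leq\rho(a+1,b+1)-\rho(a,b)$. Also $\E\gamma$ is the mixed second difference of $\rho$, so $\sum_{a,b<m}\E\gamma\leq m$.

Next fix $a$ and adjoin the columns one at a time. A dependent column $y$ multiplies the product of the nonzero eigenvalues of $XX^T$ by $1+\ell(y)^2$. Any other column multiplies it by its squared distance from the span of the earlier columns. The factors of the second kind have product at least $1$, since this product is the Gram determinant of independent integer vectors. By Lemma \ref{rank}, therefore, $\sum_{b<m}\E\lambda\leq Km$.

Put $y_{b+1}=y$. Let $q(y)$ be the squared length of the projection of the last basis vector of $\R^{b+1}$ onto $\ker X_{a,b+1}$. Define $q'(y)\leq q(y)$ in the same way, using the subspace of those $z\in\ker X_{a,b+1}$ with $\sum_jz_je(ry_j/p)=0$ for all $r\in\Gamma$. This subspace has codimension at most $2|\Gamma|$, so by symmetry among the columns $\E(q-q')\leq2|\Gamma|/(b+1)$. Note that $q(y)=1/(1+\ell(y)^2)$ for dependent $y$. Similarly, if $q'(y)\geq T^{-2}$ then $c$ may be chosen to satisfy \eqref{coeff}.

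Now choose $(a,b)$ uniformly subject to $\eta m\leq a<(1-\eta)m$ and $0\leq b-a<\eta m$. Telescoping along each diagonal shows that $\alpha+\beta$ has mean at most $(1-6\eta)/(1-3\eta)\leq1-3\eta$. So $\alpha+\beta\leq1-\eta$ with probability at least $2\eta$. The non-negative quantities
\[ m\gamma,\qquad\lambda,\qquad m^{-1}\log\det(1+X^TX),\qquad\epsilon_0^{-1}\E_y(q-q')\]
all have mean $O(1)$. By Markov's inequality we may fix $a$, $b$ and the sample so that $\alpha+\beta\leq1-\eta$ and all four are $O(1)$.

\emph{Choosing $R$ and $R'$.} Start with the dependent $x$ and the dependent $y$, of which there are at least $(1+\eta)p$ in all. We make six deletions, each of at most $\eta p/20$ points. First delete the $y$ with $q(y)<2T^{-2}$, where $T$ is large. Then delete those with $q(y)-q'(y)>T^{-2}$, taking $\epsilon_0$ small. This secures \eqref{coeff}. Next delete the rows, and the columns, in which $E$ has more than $C_1s$ nonzero entries, where $C_1$ is large.

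Among the remaining entries of $E$ with denominator greater than $Q$, take a maximal set lying in distinct rows and columns. We claim that it has at most $\eta p/20$ members if $Q$ is large. If not, we can greedily select $k\gg p/s=m$ of them, say $E_1,\dots,E_k$, which span a diagonal submatrix of $E$. Let $D$ be a nonzero minor of $X$ of maximal size, with $D=1$ if $X=0$. Then $|D|\leq e^{O(m)}$, and $E$ is the Schur complement with respect to this minor. For every $I\subseteq\{1,\dots,k\}$ the number $D\prod_{i\in I}E_i$ is therefore the determinant of an integer matrix. Considering one prime at a time, we see that the product of the denominators of the $E_i$ divides $D$. So $Q^k\leq e^{O(m)}$, which is false for large $Q$.

Delete the rows and the columns of the maximal set, and put $N=Q!$.
\end{proof}

Averaging along diagonals turns this into a statement about functions.

\begin{proposition}\label{decomp}
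There is $\epsilon=\epsilon(K)>0$ with the following property. Suppose that $f=g+\phi$, where $g$ is real and has at most $\epsilon m$ nonzero Fourier coefficients, and $\|\phi\|_2^2\leq\Lambda s$. Allow implied constants to depend on $\Lambda$.
\begin{enumerate}
\item[(i)] There are real functions $u$ and $0\leq\nu\leq1$ with $\|u\|_W\ll1$, $\|\nu\|_1\ll s$ and $|\phi-u|\ll\nu\cdot(|\phi|+1)$.
\item[(ii)] Suppose also that $|B|\leq\Lambda s$ and $\|\phi1_{B^c}\|_2^2\leq\epsilon s$. Then there are real functions $u$ and $\mu\geq0$ with $\|u\|_W\ll1$ and $\|\mu\|_1\ll1$ such that, for all $t\in[\frac14,\frac34]$,
\[ \big|\phi-u-N^{-1}\lfloor N\phi+t\rfloor\big|\leq1_B*\mu.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{approx} with $\Gamma$ the support of $\widehat g$. By \eqref{coeff} the contribution of $g$ to \eqref{error} cancels, so on $R\times R'$ we have
\begin{equation}\label{ident}
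\phi(x-y)=E(x,y)+M(x,y),\qquad M(x,y):=\sum_jc_j(y)\phi(x-y_j).
\end{equation}
For any function $\psi$, the mean over $x$ of $\sum_j|\psi(x-y_j)|$ is at most $\|\psi\|_1/s$. After at most three further deletions of $\eta p/20$ points we may therefore assume, for $x\in R$, that $\sum_j\phi(x-y_j)^2\ll1$ and, in case (ii), that
\begin{equation}\label{rows}
\sum_j(\phi1_{B^c})(x-y_j)^2\leq20\epsilon/\eta,\qquad\sum_j|(\phi1_B)(x-y_j)|\ll1.
\end{equation}
In particular $M=O(1)$. The densities $\theta,\theta'$ of $R,R'$ still satisfy $\theta+\theta'\geq1+\eta/2$.

For a function $F$ on $R\times R'$, extended by zero, write $\overline F(h)=\E_yF(y+h,y)$. If $F(x,y)=F_1(x)F_2(y)$ then $\|\overline F\|_W\leq p^{-1}\|F_1\|_2\|F_2\|_2$. By the Cauchy--Schwarz inequality,
\[ \|\overline M\|_W\leq p^{-1}(b\|\phi\|_2^2)^{1/2}(pT^2)^{1/2}\ll1.\]
Put $\omega=\overline{1_{R\times R'}}$. In the same way
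\[ \|\omega-\theta\theta'\|_W\leq\sqrt{\theta\theta'(1-\theta)(1-\theta')}\leq\theta\theta'-\tfrac12(\theta+\theta'-1),\]
so a Neumann series gives $\|1/\omega\|_W\ll1$. Set $u=\overline M/\omega$. Then $\|u\|_W\ll1$, and \eqref{ident} shows that $\phi-u=\overline E/\omega$. Part (i) follows on taking $\nu=\overline{1_{E\neq0}}$.

For (ii), call $(x,y)$ \emph{near} if there is a $j$ with $x-y_j\in B$ and $|c_j(y)|\geq\tau$. If $(x,y)$ is not near then, by \eqref{rows},
\[ |M(x,y)|\leq T(20\epsilon/\eta)^{1/2}+O(\tau)<1/(4N),\]
provided that $\epsilon=\epsilon(K)$ and $\tau=\tau(K,\Lambda)$ are small. Since $NE$ is an integer, this forces the exact identity
\[ E(x,y)=N^{-1}\lfloor N\phi(x-y)+t\rfloor.\]
At near pairs the two sides differ by $O(1)$. The proportion of $y$ for which $(y+h,y)$ is near is at most $1_B*\mu_0(h)$, where $\mu_0$ places mass $1/p$ at $y_j-y$ for each $(j,y)$ with $|c_j(y)|\geq\tau$. We have $\|\mu_0\|_1\leq T^2/\tau^2$, so a constant multiple of $\mu_0$ will serve as $\mu$.
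\end{proof}

\section{Finding a progression}\label{sec4}

In this section $p$, $A$, $s$ and the objects built from them depend on an index $i$, and limits in $i$ are taken along a fixed nonprincipal ultrafilter. An assertion is understood to hold for a set of $i$ in the ultrafilter. Thus every non-negative quantity is either bounded or tends to infinity. Fixed parameters and implied constants are independent of $i$, but may depend on the sequence and on earlier choices.

\begin{proposition}\label{struct}
Let $f=1_A$, and let $s$ be an integer with $s\to\infty$ and $p/s\to\infty$. Suppose that $H(\lambda):=\lim H_f(\lambda s)$ is finite, and that
\begin{equation}\label{avg}
\lim_{l\to\infty}\frac1{\log l}\int_1^lH(\lambda)\frac{d\lambda}\lambda=\lim_{l\to\infty}\frac1{\log l}\int_{1/l}^1H(\lambda)\frac{d\lambda}\lambda=K<\frac43.
\end{equation}
Then $d(A)=O(s)$.
\end{proposition}

We keep these hypotheses throughout the section. We may assume that $\min(|A|,p-|A|)/s\to\infty$, since otherwise there is nothing to prove. By \eqref{mono} the convergence to $H$ is locally uniform, and \eqref{avg} then gives $H(\lambda)=o(|\log\lambda|)$ as $\lambda\to0$ or $\infty$. When we apply an earlier result ``at scale $\lambda s$'' we take $m=\lfloor p/(\lambda s)\rfloor$. The rounding is harmless, again by \eqref{mono}.

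Call a real function $\phi$ \emph{regular} if $\|\phi\|_2^2\ll s$ and, for every fixed $\delta>0$, there is a real $\psi$ with $\|\psi\|_W\ll1$ and $\|\phi-\psi\|_2^2\leq\delta s$. Regular functions form a vector space. By \eqref{split} and \eqref{band}, $f_{\leq Ls}$ is regular for each fixed $L$. Call a set $V$ \emph{structured} if $|V|\gg s$ and $|V-V|\ll s$. Write $\Delta_h\phi(x)=\phi(x+h)-\phi(x)$.

Parts (ii) and (iii) of the next lemma follow \cite[\S2]{A2}. The sampling argument in (iii) is that of Croot, {\L}aba and Sisask \cite{CLS}.

\begin{lemma}\label{regular}
Let $\phi$ be regular, and fix $\delta>0$ and an integer $N\geq1$.
\begin{enumerate}
\item[(i)] The function $N^{-1}\lfloor N\phi+t\rfloor$ is regular for some $t\in[\frac14,\frac34]$, which may depend on $i$.
\item[(ii)] If $|B_0|\ll s$, there is a union $B$ of $O(1)$ structured sets with $\|\phi1_{B_0\setminus B}\|_2^2\leq\delta s$.
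\item[(iii)] Suppose that $|\phi|\leq1_B*\mu$, where $B$ is a union of a fixed number of structured sets $V_1,\dots,V_k$, and where $\mu\geq0$ and $\|\mu\|_1\ll1$. Then there are sets $P_j$ with $|P_j|\gg s$ such that $\|\Delta_{h_1}\cdots\Delta_{h_k}\phi\|_2^2\leq\delta s$ whenever $h_j\in P_j$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout, $\psi$ is a sufficiently good approximation to $\phi$ with $\|\psi\|_W\ll1$.

(i) Suppose that $\Phi$ is Lipschitz and vanishes near $0$, both uniformly in $i$. Then $\Phi\circ\phi$ is regular. To see this, replace $\phi$ by $\psi$, and approximate $\Phi(x)/x$ by a polynomial on the bounded range of $\psi$.

Only $O(s)$ points have $|N\phi|\geq1/8$. By averaging over $t$ we can arrange that, for every $j\geq2$, the value $N\phi(x)+t$ is within $4^{-j}$ of an integer for only $O(2^{-j}s)$ points $x$. Away from these points $N^{-1}\lfloor N\phi+t\rfloor$ agrees with a function $\Phi\circ\phi$ as above, and at these points the two differ by at most $1$.

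(ii) Fix a small $\delta_1>0$, and let $Z\subseteq\{x\in B_0:|\psi(x)|\geq\delta_1\}$ have size at least $\delta_1s$. Pairing $\psi$ with $1_Z\sgn\psi$ and using H\"older's inequality on the Fourier side gives
\[ \delta_1|Z|\leq\big(\|\psi\|_W\|\psi\|_2\|1_Z*1_Z\|_2\big)^{1/2}.\]
So $Z$ has additive energy $\gg s^3$, and by the Balog--Szemer\'edi--Gowers theorem \cite{TV} it has a structured subset. The constants are uniform in $Z$. After removing $O(1)$ such subsets, fewer than $\delta_1s$ points of $B_0$ with $|\psi|\geq\delta_1$ remain. Thus $\|\psi1_{B_0\setminus B}\|_2^2\leq\delta_1^2|B_0|+\delta_1s\|\psi\|_\infty^2$, which suffices.

(iii) Consider the $x$ with $1_{V_j}*\mu(x)\geq\delta_1$. At most $\|\mu\|_1/\delta_1$ of the corresponding sets $x-V_j$ can be pairwise disjoint. These $x$ therefore lie in a union $U_j$ of $O(1)$ translates of $W_j:=V_j-V_j$. Outside $\bigcup U_j$ we have $|\phi|\leq k\delta_1$, and $\|\phi\|_1\ll s$. So the squared $\ell^2$-norm of $\phi$ there is as small a multiple of $s$ as we please.

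By the Pl\"unnecke--Ruzsa inequalities \cite{TV}, $U_j':=U_j+W_j+W_j+W_j$ has size $O(s)$. The function $\chi_j=|V_j|^{-1}1_{U_j+V_j}*1_{-V_j}$ satisfies $1_{U_j}\leq\chi_j\leq1_{U_j+W_j}$ and $\|\chi_j\|_W\ll1$. Up to an acceptable error, $\phi$ is the sum of the functions $\psi_j=\psi\chi_j\prod_{j'<j}(1-\chi_{j'})$, each of bounded Wiener norm. It is enough to make $\|\Delta_h\psi_j\|_2^2/s$ small for $h\in P_j$.

Sample $M$ frequencies independently, with probabilities proportional to $|\widehat{\psi_j}|$. For some outcome this gives a trigonometric polynomial with $M$ terms and coefficient sum at most $\|\psi_j\|_W$ in absolute value, whose squared distance from $\psi_j$ in $\ell^2(U_j')$ is at most $|U_j'|\|\psi_j\|_W^2/M$. Fix $M$ large. By the pigeonhole principle there is $V_j'\subseteq V_j$, of size $\gg s$, on which all $M$ characters are as nearly constant as we please. Take $P_j=V_j'-V_j'$.
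\end{proof}

We say that sets $P_1,\dots,P_k$ \emph{annihilate} $f$ if $k\geq1$ is bounded, $|P_j|\gg s$ for each $j$, and $\|\Delta_{h_1}\cdots\Delta_{h_k}f\|_1\ll s$ uniformly for $h_j\in P_j$.

\begin{lemma}\label{annih}
There are sets which annihilate $f$.
\end{lemma}

\begin{proof}
We use Proposition \ref{decomp} twice, with $3/2$ in place of $K$. Let $\epsilon$ and $N$ be the corresponding constants. By \eqref{avg}, the set of $\lambda<1$ with $H(\lambda)<3/2$ has infinite measure with respect to $d\lambda/\lambda$.

Fix one such $\lambda_1$, and put $g=f_{>Ls}$ and $\phi=f_{\leq Ls}$. If $L$ is large then, by \eqref{split}, part (i) of the proposition applies at scale $\lambda_1s$. We obtain
\[ f=g+u+\phi_1,\qquad\|u\|_W\ll1,\qquad|\phi_1|\ll\nu\cdot(|\phi|+1).\]
Then $\|\phi_1\|_2^2\ll s$, so $\phi_1=\phi-u$ is regular. The set $\{\nu>\delta\}$ has size $O(s/\delta)$, and outside it the squared $\ell^2$-norm of $\phi_1$ is $O(\delta s)$. By Lemma \ref{regular}(ii), we can make $\|\phi_11_{B^c}\|_2^2/s$ smaller than any fixed positive number by taking $B$ to be a union of $O(1)$ structured sets.

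By \eqref{total}, the function $\lim H_u(\lambda s)$ is integrable with respect to $d\lambda/\lambda$. We may therefore fix $\lambda_2$, and put $s_2=\lambda_2s$, so that $H(\lambda_2)<3/2$, $H_u(s_2)\leq\epsilon/10$, and $g$ has at most $\epsilon p/(2s_2)$ nonzero Fourier coefficients. Choose $B=V_1\cup\dots\cup V_k$ as above, with $k\geq1$ and $\|\phi_11_{B^c}\|_2^2\leq\epsilon s_2/10$. By \eqref{split}, part (ii) of the proposition applies at scale $s_2$ to the decomposition
\[ f=(g+u_{>s_2})+(\phi_1+u_{\leq s_2}),\]
whose second term is regular. Choosing $t$ by Lemma \ref{regular}(i), we get
\[ f=g+u'+w+\phi_2.\]
Here $\|u'\|_W\ll1$, the function $Nw$ is regular and integer-valued, and $\phi_2$ is regular with $|\phi_2|\leq1_B*\mu$.

Let $\Pi=\Delta_{h_1}\cdots\Delta_{h_k}$. The function $F=N\Pi(f-w)$ is integer-valued, and
\[ H_F(\lambda s)\leq3N^24^k\big(H_g(\lambda s)+H_{u'}(\lambda s)\big)+3N^2\|\Pi\phi_2\|_2^2/(\lambda s).\]
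Since $g$ has $O(p/s)$ nonzero coefficients, $H_g(\lambda s)\leq\lambda H_f(s)+O(\lambda\log(1/\lambda))$ for $\lambda<1$. Applying \eqref{total} to $u'$, we can therefore fix $\lambda$ so that the first term is at most $1/50$. Then Lemma \ref{regular}(iii) provides sets $P_j$ such that the second term is at most $1/50$ whenever $h_j\in P_j$.

By Lemma \ref{small}, $\|F-c\|_1\leq\|F-c\|_2^2\ll s$ for some integer $c$. As $F$ has sum zero and $s=o(p)$, we have $c=0$. Since $\|w\|_2^2\ll s$, it follows that $\|\Pi f\|_1\leq\|\Pi f\|_2^2\ll s$.
\end{proof}

Next we show that the sets $P_j$ may be taken to be progressions. Intervals such as $[-s,s]$ now denote sets of integers, and $jP$ is the $j$-fold sumset.

\begin{lemma}\label{periods}
Let $v:\Zp\to\Z$ be bounded, with $\min_{c\in\Z}\|v-c\|_1/s\to\infty$. Suppose that $|P|\gg s$ and that $\|\Delta_hv\|_1\leq Cs$ for all $h\in P$, where $C$ is fixed. Then there is $d\neq0$ such that every element of $d\cdot[-s,s]$ is a sum of $O(1)$ elements of $P\cup-P$.
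\end{lemma}

\begin{proof}
We may assume that $P=-P$ and $0\in P$. Some set $B$ of the form $\{v\geq c\}$ or $\{v<c\}$ has size $n\leq p/2$ with $n/s\to\infty$, and it satisfies $|B\setminus(B+h)|\leq Cs$ for $h\in P$. Fix $j$ and let $J=\lfloor n/(4Cjs)\rfloor$. Every $h\in JjP$ has $|B\cap(B+h)|\geq3n/4$, so $|JjP|\leq4n/3<p$. The Cauchy--Davenport theorem now gives $|jP|\leq6Cjs$.

Because this bound is linear in $j$, there is a bounded power of two $j$ for which $Q=jP$ has $|Q+Q|\leq2.2|Q|$. Freiman's theorem \cite[Theorem 2.11]{N} states that a set $Q\subseteq\Zp$ with $|Q|\leq p/35$ and $|Q+Q|\leq2.4|Q|-3$ lies in a progression of length $|Q+Q|-|Q|+1$. So our $Q$ occupies at least four fifths of a progression, of difference $d$ say. Hence $Q-Q\supseteq d\cdot[-|Q|/2,|Q|/2]$.
\end{proof}

To detect jumps we use a truncated conjugate function. For a fixed integer $l\geq2$ define
\[ T_l(v;a):=\frac1p\sum_{p/(ls)<|r|\leq p/s}-\sqrt{-1}\,\sgn(r)\,\widehat v(r)e(-ra/p).\]
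This is a convolution operator. Write $X\approx Y$ if $\lim(X-Y)=o(\log l)$ as $l\to\infty$. Put $f_l=f_{(s,ls]}$. By \eqref{band} and \eqref{avg},
\begin{equation}\label{mass}
\lim\pi\|f_l\|_W\leq(K+o(1))\log l\qquad(l\to\infty).
\end{equation}

\begin{lemma}\label{jumps}
Let $v=\Pi f$, where $\Pi$ is a bounded, possibly empty, product of difference operators. Suppose that $\|\Delta_hv\|_1\ll s$ for $|h|\leq s$. Then $\|v-v_0\|_1\ll s$ for some integer-valued $v_0$ with $O(1)$ jumps, no two of which are within $O(s)$ of each other. If $v=f$ then $v_0$ takes only the values $0$ and $1$.

Let $J(a)=v_0(b)-v_0(b-1)$ if there is a jump $b$ within $O(s)$ of $a$, and let $J(a)=0$ otherwise. Then
\[ T_l(\Pi f_l;a)\approx\pi^{-1}J(a)\log l.\]
\end{lemma}

\begin{proof}
Let $\bar v(x)=s^{-1}\sum_{0\leq h<s}v(x+h)$. Then $\|v-\bar v\|_1\ll s$ and $\|\Delta_1\bar v\|_1=\|\Delta_sv\|_1/s\ll1$. For $t$ uniform in $[0,1)$, the function $v_0=\lfloor\bar v+t\rfloor$ satisfies $\E_t\|v-v_0\|_1=\|v-\bar v\|_1$ and $\E_t\|\Delta_1v_0\|_1=\|\Delta_1\bar v\|_1$. Fix a suitable $t$, and absorb each interval of constancy of length $O(s)$ into the nearest longer one on its left. This gives the first statement.

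In the rest of the proof implied constants do not depend on $l$. Summing by parts, for $0<|r|\leq p/s$ we have
\[ -\sqrt{-1}\,\sgn(r)\,\widehat v(r)=\frac p{2\pi|r|}\sum_bJ(b)e(rb/p)+O(s),\]
where $b$ runs over the jumps. The sum $\sum_{p/(ls)<r\leq p/s}r^{-1}\cos(2\pi r(b-a)/p)$ is $\log l+O(1)$ if $b$ is within $O(s)$ of $a$. Otherwise it tends to $0$, by Abel summation. Hence $T_l(v;a)\approx\pi^{-1}J(a)\log l$.

The same formula shows that $|\widehat v(r)|\ll ls$ in the range of summation. By \eqref{split}, the frequencies with $|\widehat f(r)|>ls$ contribute $O(H_f(ls))$ to $T_l(v;a)$. Those with $|\widehat f(r)|\leq s$ contribute $O(1)$. So $T_l(v;a)\approx T_l(\Pi f_l;a)$.
\end{proof}

The idea of the next lemma is that each direction in which $f$ jumps contributes at least $1$ to $K$.

\begin{lemma}\label{one}
There is $d\neq0$ such that $\|\Delta_hf\|_1\ll s$ for all $h\in d\cdot[-s,s]$.
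\end{lemma}

\begin{proof}
Let $P_1,\dots,P_k$ annihilate $f$, with $k$ minimal. We shall use repeatedly that $\Delta_{h+h'}v$ is the sum of $\Delta_hv$ and a translate of $\Delta_{h'}v$. In particular $P_j$ may be replaced by a bounded sumset of $P_j\cup-P_j$.

For each $j$ there are $h_{j'}\in P_{j'}$, for $j'\neq j$, such that $v=\prod_{j'\neq j}\Delta_{h_{j'}}f$ satisfies the hypothesis of Lemma \ref{periods}. For $k=1$ this is our assumption on $|A|$. For $k\geq2$ it follows from minimality, since $v$ has sum zero. Treating the $j$ in turn, we may thus assume that $P_j=d_j\cdot[-s,s]$. Suppose for a contradiction that $k\geq2$.

\emph{No two of the $d_j$ satisfy a bounded linear relation.} Suppose, say, that $d=ad_1=bd_2$ with $a,b$ bounded nonzero integers. Let $v=\Delta_{h_3}\cdots\Delta_{h_k}f$ with $h_j\in P_j$, and let $h\in d\cdot[-s,s]$. The average of $\Delta_hv(x+h')$ over $h'\in d\cdot[1,2^{k+2}s]$ is at most $1/2$ in modulus, by telescoping. This average differs from $\Delta_hv$ by $O(s)$ in $\ell^1$. As $\Delta_hv$ is integer-valued, $\|\Delta_hv\|_1\ll s$, which contradicts minimality.

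Consequently, for $j\neq j'$, the shortest nonzero vector of the lattice $\{(a,b):ad_j\equiv bd_{j'}\pmod p\}$ has length $\xi\to\infty$. The lattice has determinant $p$, so a square of side $M$ contains $O(1+M/\xi+M^2/p)$ of its points. Taking $M\asymp s$ and $M\asymp p/s$, we obtain two facts:
\begin{enumerate}
\item[(a)] every translate of $P_j$ meets $P_{j'}$ in $o(s)$ points;
\item[(b)] the sets $\Omega_j=\{r:\|rd_j/p\|_{\R/\Z}\leq1/s\}$ satisfy $|\Omega_j\cap\Omega_{j'}|=o(p/s)$.
\end{enumerate}

\emph{The contribution of one direction.} Dilate so that $d_1=1$, and let $Z_l=\{a:|T_l(f_l;a)|\geq1\}$. For fixed $l$, the function $T_l(f_l;\cdot)$ has squared $\ell^2$-norm $O(s)$ and changes by $O(1/s)$ between consecutive points. So $Z_l$ is covered by $O(1)$ intervals of length $s$.

Take $h_j^0\in P_j$, for $j\geq2$, with $\|\Delta_{h_2^0}\cdots\Delta_{h_k^0}f\|_1/s\to\infty$. Let $h_j'\in P_j$ be independent and uniform, and consider the $2^{k-1}$ tuples with $h_j\in\{h_j',h_j^0-h_j'\}$. By (a), with probability $1-o(1)$ none of these tuples has a nontrivial sum $\sum\varepsilon_jh_j$, with $\varepsilon_j\in\{0,\pm1\}$, lying in $Z_l-Z_l$. A diagonal argument gives one choice of the $h_j'$ which has this property for every fixed $l$.

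For one of the tuples, the operator $\Pi=\Delta_{h_2}\cdots\Delta_{h_k}$ satisfies $\|\Pi f\|_1/s\to\infty$. Lemma \ref{jumps} applies to $\Pi f$. Since $\Pi f$ has sum zero, there is a point $a$ with $|J(a)|\geq1$. Now $T_l(\Pi f_l;a)$ is a signed sum of $2^{k-1}$ values of $T_l(f_l;\cdot)$, at most one of which is taken at a point of $Z_l$. That value must have modulus at least $(\pi^{-1}-o(1))\log l$, and therefore
\[ \lim\frac1p\sum_{r\in\Omega_1}|\widehat{f_l}(r)|\geq(\pi^{-1}-o(1))\log l.\]
The same holds for $\Omega_2$. By (b) and the bound $|\widehat{f_l}|\leq ls$, the overlap contributes nothing in the limit. Comparing with \eqref{mass} gives $K\geq2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{struct}]
Dilate so that $d=1$ in Lemma \ref{one}, and apply Lemma \ref{jumps} to $f$. Consider the integer sequences $a=O(p)$, two of them being identified if they differ by $O(s)$. They form a totally ordered abelian group, on which $J$ is a well-defined function of period $p$. Its support $S$ is nonempty and has boundedly many points in each period. The values of $J$ along $S$ are alternately $1$ and $-1$.

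By Lemma \ref{jumps} and \eqref{mass}, for any fixed finite list of real numbers $t_j$ and any points $a_j$ we have
\begin{equation}\label{test}
\Big|\sum_jt_jJ(a_j)\Big|\leq K\lim\max_r\Big|\sum_jt_je(ra_j/p)\Big|.
\end{equation}
We derive two rules from this. The test functions are of the kind used by Saeki \cite{Sa} and by Mudge and Pham \cite{MP} to study idempotents of small norm.

\emph{Rule 1: if $x-h,x,x+h\in S$ then $J(x-h)=J(x+h)$.} Otherwise, use the weights $J(x-h)$, $2J(x)$, $J(x+h)$ at these three points. Then \eqref{test} gives $4\leq2\sqrt2K$, which is false.

\emph{Rule 2: if $x,x+h,y\in S$ then $y+h\in S$ or $y-h\in S$.} Suppose not, and let $\sigma=J(x)J(x+h)$. Use the weights $J(x)\cdot(\sigma/2,2,2\sigma)$ at $x-h,x,x+h$, and the weights $J(y)\cdot(-\sigma,2,-\sigma)$ at $y-h,y,y+h$. By Rule 1 the left side of \eqref{test} is at least $6$. For $|\zeta|=1$ we have the identity
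\[ |2+2\zeta+\bar\zeta/2|+|2-\zeta-\bar\zeta|=9/2,\]
so $6\leq9K/2$, which is false.

Let $h$ be the least gap between consecutive points of $S$. We claim that $S=T\cup(T+h)$, where $T$ consists of every second point of $S$ and is an infinite arithmetic progression. This is clear if all gaps equal $h$. Otherwise $S$ splits into finite maximal runs of step $h$, each with at least two points by Rule 2.

Suppose that after translation a run is $\{0,h,\dots,(k-1)h\}$, with $k\geq3$. Put $j=\lfloor k/2\rfloor$. Rule 2, applied to the point $jh$ and the difference $(j+1)h$, shows that $(2j+1)h\in S$. Hence $k$ is even, and $(k+1)h$ is the next point of $S$ after the run. But then $J((k+1)h)=-J((k-3)h)$, contrary to Rule 1.

So every run has two points. Let $T$ be the set of their left ends, and let $a>2h$ be the least gap in $T$. Then $a-h\in S-S$. If $y\in T$ then $y+a-h\notin S$, because this point lies strictly between $y+h$ and $y+a$. By Rule 2, $y-a+h\in S$. This point is not in $T$, so $y-a\in T$. The claim follows.

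Let $k$ be the number of points of $T$ in a period. Apart from $O(s)$ points, $A$ is a union of $k$ intervals of equal length, spaced $p/k$ apart. So $A$ differs in $O(s)$ points from $\{x:kx\in I\}$ for some interval $I\subseteq\Zp$. This set is a progression, and after changing its length by $O(s)$ it has size $|A|$.
\end{proof}

\section{Proofs of the main theorems}\label{sec5}

We begin by removing the sequences from Proposition \ref{struct}.

\begin{lemma}\label{gap}
There are absolute constants $c,C>0$ such that, if $d=d(A)\geq1$, then
\[ \int_0^dH_{1_A}(s)\frac{ds}s\geq\Big(\frac4\pi+c\Big)\log d-C.\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of sets for which $U=\log d\to\infty$ and the mean of $H_{1_A}(e^t)$ over $0\leq t\leq U$ is at most $4/\pi+o(1)$. Take $\tau$ uniform in $[\sqrt U,U-\sqrt U]$, and consider the random function $h(t)=H_{1_A}(e^{\tau+t})$. By \eqref{mono} it lies in the space of non-negative functions satisfying $h(t)\leq e^{|t-t'|}h(t')$, which we give the topology of locally uniform convergence. The sets $\{h(0)\leq M\}$ are compact, so the laws of these random functions are tight. A subsequence converges to a translation-invariant law with $\E h(0)\leq4/\pi$.

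By the ergodic theorem, the forward and backward averages of almost every $h$ converge to a common limit, whose mean is at most $4/\pi$. Choose $h$ in the support of the law for which this limit is at most $4/\pi$. Along a further subsequence, $h$ is the limit of functions $H_{1_A}(e^{\tau+t})$ with $\tau\in[\sqrt U,U-\sqrt U]$.

Put $s=\lfloor e^\tau\rfloor$. Then $s\to\infty$ and $p/s\geq d/s\to\infty$. Since $4/\pi<4/3$, Proposition \ref{struct} gives $d=O(s)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $d=d(A)\geq1$. After a dilation, $|A\triangle I|=d$ for an interval $I$ of size $n=|A|$. We split \eqref{total} at $s=d$, and we use the bound $|\widehat{1_I}(r)|\leq p/(1+|r|)$ for $|r|\leq p/2$.

The function $\Psi(x)=\int_d^\infty\log(1+x^2/s^2)\,ds$ is convex, with derivative $2\arctan(x/d)$. Also $\E_r\Psi'(|\widehat{1_I}(r)|)^2\ll1/d$. By the Cauchy--Schwarz inequality and Parseval's identity,
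\[ \E_r\Psi(|\widehat{1_A}|)\geq\E_r\Psi(|\widehat{1_I}|)-O(d^{-1/2})\|1_A-1_I\|_2=\E_r\Psi(|\widehat{1_I}|)-O(1).\]
In view of Lemma \ref{gap}, it remains to show that
\begin{equation}\label{interval}
\int_0^dH_{1_I}(s)\frac{ds}s\leq\frac4\pi\log d+O(1).
\end{equation}
Now $\int_0^d\log(1+x^2/s^2)\,ds$ is at most $d\log(1+x^2/d^2)+2d$, and also at most $\pi x$. By the first bound, the frequencies $|r|\leq p/d$ contribute $O(1)$ to \eqref{interval}. By the second, the others contribute at most
\[ 2\sum_{p/d<r<p/2}\frac{|\sin(\pi rn/p)|}r+O(1).\]
Insert the expansion $|\sin x|=\frac2\pi-\frac4\pi\sum_{k\geq1}\frac{\cos2kx}{4k^2-1}$. For $|\theta|\leq\pi$, the sum of $r^{-1}\cos r\theta$ over any interval of positive integers is bounded below by an absolute constant. Indeed the terms with $r|\theta|\leq1$ are positive, and the rest sum to $O(1)$. This gives \eqref{interval}.
\end{proof}

By Theorem \ref{thm2}, a set which competes with the progressions differs from one of them in boundedly many points. At density one half, such perturbations are ruled out by the following sharp inequality. Its proof uses a variational bound for Mahler measure, related to one in \cite[\S3]{A2}.

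\begin{lemma}\label{halfline}
Let $z$ be a nontrivial character of a torus, and let $w$ be a finite integer combination of characters. Then, with respect to Haar measure,
\[ \int\Big(\Big|\frac1{1+z}+w\Big|-\Big|\frac1{1+z}\Big|\Big)>0\]
unless $1+(1+z)w$ is plus or minus a character.
\end{lemma}

\begin{proof}
Order the characters by embedding the dual group in $\R$, with $z$ positive. Expand $F=w+\sum_{k\geq0}(-z)^k$ formally as $\sum_{j\geq0}c_j\chi_j$, where $\chi_0<\chi_1<\cdots$ and the $c_j$ are nonzero integers. Fix $s>0$, and define $\rho\in(0,1)$ by $s^2=\rho/(1-\rho)^2$. Then $s^2|1+z|^2+1=|1+\rho z|^2/(1-\rho)^2$, so
\begin{equation}\label{pure}
\exp\int\log(s^2+|1+z|^{-2})=\frac1{(1-\rho)^2}=s^2+\frac1{1-\rho}.
\end{equation}
Put
\[ g=\sum_j\rho^j\sgn(c_j)\chi_j,\qquad\Sigma=\sum_j\rho^j|c_j|,\qquad\kappa=\sum_ic_i\overline{\chi_i}\sum_{j>i}\rho^j\sgn(c_j)\chi_j.\]
We claim that, with norms now taken in $L^2$ of the torus,
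\begin{equation}\label{szego}
\exp\int\log(s^2+|F|^2)\geq s^2+\frac{\Sigma^2}{D},\qquad D:=\|g\|^2+\|\kappa\|^2/s^2.
\end{equation}
Suppose first that $\sum|c_j|<\infty$. Then $F\bar g$ is $\Sigma+\bar\kappa$ plus a series in positive characters. For $\lambda>0$ let $b=(\lambda-\bar\kappa)/s$. Then $sb+F\bar g$ is $\lambda+\Sigma$ plus a series in positive characters. Jensen's inequality for ordered groups \cite[\S8.4]{R} says that the geometric mean of the modulus of such a series is at least the modulus of its constant term. On the other hand
\[ |sb+F\bar g|^2\leq(s^2+|F|^2)(|b|^2+|g|^2),\]
and the last factor has arithmetic mean $\lambda^2/s^2+D$. So the left side of \eqref{szego} is at least $(\lambda+\Sigma)^2/(\lambda^2/s^2+D)$, and taking $\lambda=s^2D/\Sigma$ gives the claim. For our actual $F$, apply this with $c_j$ replaced by $r^jc_j$ and let $r\to1$. The damped series converge to $F$ wherever $z\neq-1$ and are $O(1/|1+z|)$, so dominated convergence applies.

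Now $\|g\|^2=1/(1-\rho^2)$, and the triangle inequality in $i$ gives $\|\kappa\|\leq\rho\Sigma/\sqrt{1-\rho^2}$. Since $\Sigma\geq1/(1-\rho)$,
\[ \frac{\Sigma^2}D\geq\frac{1-\rho^2}{\Sigma^{-2}+\rho(1-\rho)^2}\geq\frac1{1-\rho}.\]
Equality requires that $|c_j|=1$ for all $j$, and that the summands of $\kappa$ be positive multiples of one another. Comparing their lowest terms, $c_ic_{i+1}\chi_{i+1}\overline{\chi_i}$ must then be independent of $i$. It equals $-z$ for large $i$, so $(1+z)F=c_0\chi_0$.

Outside this case, the left side of \eqref{szego} strictly exceeds \eqref{pure} for every $s$. Take logarithms and integrate over $s$. Fubini's theorem applies because
\[ \int_0^\infty\Big|\log\frac{s^2+x^2}{s^2+y^2}\Big|\,ds=\pi|x-y|\qquad(x,y\geq0)\]
and $w$ is bounded. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Taking complements changes the Wiener norm by an amount depending only on the size of the set, so we may work with sets of size $(p+1)/2$. The progression $I=\{0,2,4,\dots,p-1\}$ has $\widehat{1_I}(r)=1/(1+e(r/p))$ for $r\neq0$. This gives the stated value of $L(\lfloor p/2\rfloor,p)$.

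If the theorem fails, there is a sequence of non-progressions $A$, with $p\to\infty$, such that $\|1_A\|_W\leq\|1_I\|_W+o(1)$. By Theorem \ref{thm2}, $d(A)$ is bounded. After affine changes of variable and passing to a subsequence, we have $1_A=1_I+\sum_{j\leq k}\varepsilon_j1_{\{x_j\}}$, where $k$ and the signs $\varepsilon_j$ are fixed and $\sum\varepsilon_j=0$. We may also assume that each fixed integer linear relation among $1,x_1,\dots,x_k$ either eventually holds modulo $p$ or eventually fails.

Let $\Lambda$ be the quotient of $\Z^{k+1}$ by the relations which eventually hold. It is torsion-free because $p\to\infty$, so its dual is a torus. Let $z,\xi_1,\dots,\xi_k$ be the characters of this torus given by the generators, and note that $z$ is nontrivial. For uniform $r$, the law of $(e(r/p),e(rx_1/p),\dots,e(rx_k/p))$ converges to that of $(z,\xi_1,\dots,\xi_k)$ under Haar measure, as one sees from the Fourier coefficients.

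Put $w=\sum\varepsilon_j\xi_j$. The integrand in Lemma \ref{halfline} is bounded, and it is continuous off a null set. Hence $\|1_A\|_W-\|1_I\|_W$ converges to the integral in that lemma, which therefore is not positive. It follows that $1+(1+z)w$ is plus or minus a character. Evaluating at the identity shows that the sign is plus.

For large $p$, then, there is $b\in\Zp$ with $(1+e(r/p))\widehat{1_A}(r)=e(rb/p)$ for all $r\neq0$. So $A=I+b$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We use \cite[Theorem 3.1]{A2}. It states that if a finite set $A'\subseteq\Z$ is not a progression, then $\int_0^1|\sum_{a\in A'}e(a\theta)|\,d\theta$ exceeds the corresponding integral for a progression of the same size by at least $1/32000$.

If our theorem fails then, after taking complements, there is a sequence of non-progressions $A$ of size $n=o(p)$ with $\|1_A\|_W\leq L(n,p)+o(1)$. As before, we may assume that $1_A=1_I+\sum_{j\leq k}\varepsilon_j1_{\{x_j\}}$, where now $I=\{0,\dots,n-1\}$. We may also assume that the linear relations modulo $p$ among $1,n,x_1,\dots,x_k$ stabilise.

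By Dirichlet's theorem there is an integer $1\leq Q\leq(p/n)^{1/2}$ such that each $Qx_j$ is congruent to an integer $x_j'=o(p)$. Also $Qn=o(p)$. Thus $Q\cdot A$ lifts to a set $A'\subseteq\Z$, which is not a progression, and $Q\cdot I$ lifts to $I'=\{0,Q,\dots,(n-1)Q\}$. For large $p$, a fixed linear relation holds among $Q,Qn,x_1',\dots,x_k'$ in $\Z$ if and only if it holds among $1,n,x_1,\dots,x_k$ modulo $p$. So the random vectors
\[ \big(e(r/p),e(rn/p),(e(rx_j/p))_j\big)\quad\text{and}\quad\big(e(Q\theta),e(Qn\theta),(e(x_j'\theta))_j\big),\]
with $r$ and $\theta$ uniform, have the same limiting law. In this law the first coordinate is uniform on the circle.

Integrate against both laws the function
\[ (z,\zeta,\xi_1,\dots,\xi_k)\mapsto\Big|\frac{1-\zeta}{1-z}+\sum_j\varepsilon_j\xi_j\Big|-\Big|\frac{1-\zeta}{1-z}\Big|,\]
which is bounded and is continuous where $z\neq1$. The first integral is $\|1_A\|_W-L(n,p)+o(1)$, and the second is the difference between the $L^1$-norms for $A'$ and $I'$. Hence $\|1_A\|_W\geq L(n,p)+1/32000-o(1)$, a contradiction.
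\end{proof}

\section{What remains}

Our arguments use compactness, and we give no values for the constants or for the threshold in Theorem \ref{thm1}. We have also not proved the exact inequality $\|1_A\|_W\geq L(|A|,p)$ for sizes other than those in Theorems \ref{thm1} and \ref{thm3} and their complements. By Theorem \ref{thm2}, a counterexample would lie within a bounded number of points of a progression. To exclude this one needs versions of Lemma \ref{halfline} for the other rational approximations to $|A|/p$, and for the case in which there is no good approximation. We expect the inequality to hold for every prime and every size.

\end{document}
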